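\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{\sc Theorem}
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{corollary}{\sc Corollary}[section]
\theoremstyle{remark}
\newtheorem{definition}{\sc Definition}[section]
\newtheorem{remark}{\it Remark}[section]
\newcommand{\CM}{\mathbb{C}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\Qt}{\mathcal{Q}}
\newcommand{\Rt}{\mathcal{R}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Ft}{\mathcal{F}}
\newcommand{\OM}{\mathcal{O}}
\newcommand{\dd}{\partial}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Resurgence of perturbative expansions in quantum mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a resurgent form of the $D=1$ quantum Morse lemma: for a polynomial Hamiltonian, the Borel transform of the normal form has an endless analytic continuation. Hence the perturbation series of a harmonic oscillator with an arbitrary polynomial perturbation are resurgent. The proof goes through the resurgence of WKB expansions for equations of any order, with turning points of any multiplicity.
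\end{abstract}
\maketitle

\section*{Introduction}
This paper deals with the Borel transforms of the series attached to a perturbed harmonic oscillator with one degree of freedom. Garay's quantum Morse lemma shows that they converge near the origin, and his paper recalls the conjecture that, for certain polynomial perturbations, the series are resurgent (\cite{Garay}). We prove this for \emph{every} polynomial in $q,p,\hbar$ with a Morse critical point, both for the normal form and for all the energy levels. On the way, we prove that WKB expansions are resurgent for equations of any order with rational coefficients.

Resurgence is meant in the sense of \cite{CNP,KS}: the Borel transform can be continued along any path of length at most $L$ which avoids a finite set depending on $L$.

The conjecture goes back to Voros, Zinn-Justin and \'Ecalle (\cite{Voros,Zinn,Ecalle}), and it underlies the exact quantisation formulas of \cite{DDP} (see also \cite{GGS}). The local statement appears, for self-adjoint operators, in \cite{HS}. It has since been carried to Toeplitz operators and to ground states in higher dimension (\cite{Reguer,Deleporte}). The global results that we know of concern WKB solutions of second order equations. Getmanenko and Tamarkin continued their Borel transforms in a cone of directions (\cite{GT}). The closest work is Nikolaev's, on resurgence for Schr\"odinger equations all of whose turning points are simple (\cite{Nikolaev}). In the spectral problem the Morse point is a double turning point, and a perturbation involving $p$ leads to an equation of arbitrary order.

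We expand the solution into integrals over simplices, as is classical for the ramified Cauchy problem (\cite{HLW,Kobayashi}). We then deform the simplices by Lipschitz maps, following Sauzin's treatment of convolution products (\cite{Sauzin}). The new ingredient is the deformation itself (Section \ref{S::paths}). It rests on a \L ojasiewicz inequality for the action on a space of coloured paths, and on a homological bound akin to the support property of Kontsevich and Soibelman (\cite{KoSo}). No Stokes geometry is needed.

We do not compute Stokes constants, and we make no claim on the normalising automorphism. The singularities are confined to a finitely generated group, which we identify with the group of instanton actions only for Schr\"odinger operators. Borel summability is false in this generality (Remark \ref{R::sharp}).

\section{The resurgent quantum Morse lemma}

\subsection{The $\Qt$-algebra}
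We follow the notation of \cite{Garay}, writing $x=a^\dag$ and $y=a=\hbar\dd$, where $\dd=\dd_x$. Thus $\widehat\Qt$ is the algebra of formal series in $x,y,\hbar$ with $\hbar$ central and $[y,x]=\hbar$. The operators $q,p$ are linear combinations of $x,y$ with $[p,q]=-i\hbar$. The principal symbol $\sigma(f)$ is the class of $f$ modulo $\hbar$. The \emph{Borel transform} is
$$B\Big(\sum_k w_k\hbar^k\Big)=\sum_k w_k\frac{\xi^k}{k!}.$$
The subalgebra $\Qt\subset\widehat\Qt$ and the ring $\CM_\hbar\{z\}\subset\CM[[z,\hbar]]$ consist of the series with a convergent Borel transform. All automorphisms fix $\hbar$.

Assume that $\sigma(f)$ vanishes at the origin and has a non-degenerate critical point there. The quantum Morse lemma (\cite{Garay}, Theorem 1 and its corollary) gives, for $f\in\Qt$, an automorphism $\varphi$ of $\Qt$ and a series $u\in\CM_\hbar\{z\}$ such that
\begin{equation}\label{E::Morse}
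u(\varphi(f),\hbar)=xy.
\end{equation}
Let $v$ be the inverse of $u$ with respect to $z$, so that $\varphi(f)=v(xy,\hbar)$. The perturbative expansions of the spectrum of $f$ are the series $E_n=v(n\hbar,\hbar)$, $n\geq0$ (see Subsection \ref{SS::spectrum}).

\subsection{Resurgent series}
\begin{definition}[\cite{CNP,KS}]
A \emph{filtered set} is an increasing family $\Omega=(\Omega_L)_{L\geq0}$ of finite subsets of $\CM$, empty for small $L$, such that $\Omega_L=\bigcap_{L'>L}\Omega_{L'}$. A path $\gamma$ starting at $0$ and parametrised by arc length is \emph{allowed} if $\gamma(\ell)\notin\Omega_\ell$ for all $\ell$. A series $w\in\CM[[\hbar]]$ is \emph{$\Omega$-resurgent} if $Bw$ converges and can be continued along every allowed path. It is \emph{resurgent} if this holds for some $\Omega$.
\end{definition}
Such Borel transforms are the holomorphic functions on a Riemann surface $\Rt_\Omega$ spread over $\CM$ (\cite{KS}, Section 3). A series $w(\mu,\hbar)$ with coefficients entire in $\mu$ is an \emph{$\Omega$-resurgent family} if $Bw$ is holomorphic on $\CM\times\Rt_\Omega$.

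Let $\Omega^\infty_L$ be the set of the sums $\xi_1+\dots+\xi_m$ with $m\geq 1$, $\xi_k\in\Omega_{L_k}$ and $\sum L_k\leq L$. This defines a filtered set $\Omega^\infty$. The only result of resurgence theory that we need is the following estimate of Kamimoto and Sauzin, written for our normalisation of $B$.

\begin{proposition}[\cite{KS}, Section 4; \cite{Kamimoto}, Corollary 3.10]\label{P::KS}
If $w_1,\dots,w_m$ are $\Omega$-resurgent and have no constant term, their product is $\Omega^\infty$-resurgent. For each compact $K\subset\Rt_{\Omega^\infty}$ there are a compact $K'\subset\Rt_\Omega$ and a constant $C$, independent of $m$ and of the $w_k$, such that
$$\sup_K|B(w_1\cdots w_m)|\leq\frac{C^m}{m!}\prod_{k}\sup_{K'}|Bw_k|.$$
\end{proposition}

\begin{corollary}\label{C::nonlinear}
Let $R(\mu,\hbar)$ be an $\Omega$-resurgent family with $R(\mu,0)=0$. Then $\log(1+R)$ is an $\Omega^\infty$-resurgent family. For every $\mu_0\in\CM$, the solution $\mu(\hbar)$ of $\mu=\mu_0+R(\mu,\hbar)$ is $\Omega^\infty$-resurgent.
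\end{corollary}
\begin{proof}
We have $\log(1+R)=-\sum_{m\geq1}(-R)^m/m$ and, by Lagrange's formula,
$$\mu(\hbar)=\mu_0+\sum_{m\geq1}\frac1{m!}\,\dd_\mu^{m-1}(R^m)(\mu_0,\hbar).$$
By Proposition \ref{P::KS} and Cauchy's inequalities in $\mu$, the Borel transforms of both series converge uniformly on compact sets.
\end{proof}

\subsection{Statement of the theorems}
\begin{theorem}\label{T::Morse}
Let $f$ be a polynomial in $q,p,\hbar$ whose principal symbol vanishes at the origin and has a non-degenerate critical point there. Let $u$ satisfy \eqref{E::Morse} and let $v$ be its inverse. For every sufficiently small $z\in\CM$ there is a filtered set $\Omega$, contained in a finitely generated subgroup of $\CM$, such that the series
$$u(z+\hbar\mu,\hbar),\qquad v(z+\hbar\mu,\hbar)$$
are $\Omega$-resurgent for all $\mu\in\CM$.
\end{theorem}
The proof is given in Section \ref{S::proof}. The choice $z=0$, $\mu=n$ settles the conjecture.

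\begin{corollary}
The perturbative expansions $E_n$ of the spectrum of $f$ are all resurgent, with a filtered set independent of $n$.
\end{corollary}

\begin{remark}
This applies to $p^2+q^2+tg(t,q,p)$ for any polynomial $g$ and any small $t$, once the critical point is moved to the origin and the critical value is subtracted. The operator need not be self-adjoint.
\end{remark}

\begin{remark}\label{R::sharp}
The theorem is false for a general $f\in\Qt$: take $f=xy+\hbar w(\hbar)$, where $Bw$ has a natural boundary.

Nor can one add Borel summability in almost all directions. The ground state of $p^2+q^2+\hbar q^4$ has the expansion $\sum e_k\hbar^{2k+1}$, where the $e_k$ are the coefficients of the quartic oscillator. They satisfy $|e_k|\sim C(3/2)^k\,\Gamma(k+\frac12)$ (\cite{HaSi}), so the Borel transform is entire of order $2$. By the Phragm\'en--Lindel\"of principle, it cannot have at most exponential growth on a dense set of rays.
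\end{remark}

We deduce Theorem \ref{T::Morse} from a result on WKB expansions. Consider an operator
$$g=g_0(x,\hbar\dd)+\hbar\,g_1(x,\hbar\dd,\hbar,\mu),$$
where $g_0,g_1$ are rational in $x$ and polynomial in the other variables. Let $y_0(x),\dots,y_{d-1}(x)$ be the roots of $g_0(x,y)$, repeated according to multiplicity, and assume that $y_0$ is simple.

Let $T\subset\CM$ be a non-empty finite set containing the poles of the coefficients of $g$, the zeros of the leading coefficient of $g_0$, and the points where two different roots meet. Let $X$ be a finite connected covering of $\CM\setminus T$ on which all the roots are single valued. As $\dd_yg_0(x,y_0)$ has no zero on $X$, there is a unique series
$$P=y_0(x)+\sum_{k\geq1}P_k(x,\mu)\hbar^k,\qquad P_k\in\OM(X\times\CM),$$
such that $\exp(\hbar^{-1}\int P\,dx)$ is formally annihilated by $g$.

\begin{theorem}\label{T::WKB}
For every path $\alpha$ in $X$, the series $\int_\alpha P\,dx$ is a resurgent family. Its filtered set can be taken inside a finitely generated subgroup of $\CM$.
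\end{theorem}
Nothing is assumed on the turning points, on the other roots, or on the behaviour at infinity. The order of $g_1$ may exceed that of $g_0$. The proof occupies Sections \ref{S::paths} to \ref{S::WKB}.

\section{Differential calculus on coloured paths}\label{S::paths}
Put $\lambda_i=y_0-y_i$ and $\lambda_{ij}=\lambda_i-\lambda_j$. We call the indices \emph{colours}. In this section two colours with the same function $\lambda_i$ are identified, so that $\lambda_{ij}$ has no zero on $X$ for $i\neq j$. The colour $0$ is identified with no other.

We fix two points $x_-,x_+\in X$ and use $x$ as a local coordinate. Unless otherwise stated, the constants of this section depend only on these data.

\subsection{The surface near its punctures}
Put $\rho(x)=\dist(x,T)$. The metric $|dx|/\rho$ on $X$ is complete. At each puncture $\tau$ of $X$, choose a coordinate $\zeta$ with $x=t+\zeta^e$, $t\in T$, or $x=\zeta^{-e}$. Choose also two concentric punctured discs $U_\tau\subset U'_\tau$ of different radii, the $U'_\tau$ being disjoint and avoiding $x_\pm$.

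Write $i\sim_\tau j$ if the form $\lambda_{ij}dx$ is holomorphic at $\tau$. This is an equivalence relation. On $U'_\tau$ the metric is comparable to $|d\zeta/\zeta|$. For $i\neq j$, the function $\rho|\lambda_{ij}|$ is comparable there to $|\zeta|^k$, where $k-1$ is the order of $\lambda_{ij}dx$ at $\tau$. Hence, for $i\neq j$:
\begin{enumerate}
\item[(a)] $|\lambda'_{ij}|\leq C_0|\lambda_{ij}|/\rho$ on $X$, so $|\lambda_{ij}|$ varies by a bounded factor along paths of bounded length;
\item[(b)] $\rho|\lambda_{ij}|$ has a positive lower bound outside the union of the $U_\tau$ for which $i\sim_\tau j$;
\item[(c)] if $i\sim_\tau j$, then $|\int_\tau^x\lambda_{ij}dx|\leq C\rho|\lambda_{ij}|(x)$ on $U_\tau$.
\end{enumerate}

Let $\eta=(\eta_i)$ be a tuple of smooth closed $1$-forms on $X$, indexed by the colours. We call it \emph{tame} if the coefficients of $\eta_i-\eta_j$ in the basis $dx,d\bar x$ are $O(|\lambda_{ij}|)$ and their first derivatives are $O(|\lambda_{ij}|/\rho)$. By (a), the tuple $(\lambda_idx)$ is tame.

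We call $\eta$ \emph{admissible} if it is real and $\eta_i=r_{\tau,i}\,d\arg\zeta$ on each $U_\tau$, with constants such that $r_{\tau,i}=r_{\tau,j}$ whenever $i\sim_\tau j$. By (b), admissible tuples are tame.

\subsection{Action and defect}
A \emph{colouring} is a step function $\kappa$ from $[0,1]$ to the set of colours, taken up to null sets. We write $|\kappa|$ for the measure of $\{\kappa\neq0\}$. The distance between two colourings is the measure of the set where they differ.

A \emph{coloured path} is a pair $(\kappa,c)$, where $c:[0,1]\to X$ is a Lipschitz path from $x_-$ to $x_+$. We put
$$S^\eta(\kappa,c)=\int\eta_{\kappa(s)}(c'(s))\,ds,\qquad S(\kappa,c)=\int\lambda_{\kappa(s)}(c(s))\,c'(s)\,ds,$$
and call $S$ the \emph{action}.

Fix $\varepsilon>0$ with $\varepsilon\leq1/10$ and $4(d+1)C_0\varepsilon\leq1$. For an integer $N\geq2$, the path $c$ is \emph{$N$-slow} if $|c'|\leq\varepsilon N\rho(c)$. When working with an $N$-slow path we rescale the parameter interval to $[0,N]$, so that $|c'|\leq\varepsilon\rho(c)$. For $1\leq m\leq N-1$, put $I_m=[m-1,m+1]$ and $\rho_m=\rho(c(m))$. On $I_m$ we have $|\log(\rho(c)/\rho_m)|\leq\varepsilon$.

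If $Y$ is a Lipschitz function vanishing at $0$ and $N$, an integration by parts gives
\begin{equation}\label{E::variation}
\frac{d}{dz}S(\kappa,c+zY)\Big|_{z=0}=\int_0^N\pi\,Y'ds,
\end{equation}
where
$$\pi(s)=\lambda_{\kappa(s)}(c(s))-\int_0^s\lambda'_\kappa(c)\,c'.$$
Thus critical points of the action correspond to constant $\pi$. Let $\langle\cdot\rangle_m$ denote the mean over $I_m$. We define the \emph{defect} of $(\kappa,c)$ by
$$D=\sum_{m=1}^{N-1}\int_{I_m}|\pi_m|\,ds,\qquad\pi_m=\rho_m\big(\pi-\langle\pi\rangle_m\big).$$
For each $m$, choose a colour $i_m$ taken by $\kappa$ on a subset of $I_m$ of measure at least $2/d$.

\begin{lemma}\label{L::majority}
We have $\displaystyle\sum_m\rho_m\int_{I_m}|\lambda_\kappa(c)-\lambda_{i_m}(c)|\,ds\leq2(d+1)D$.
\end{lemma}
\begin{proof}
Work in $L^1(I_m)$ and put
$$\phi=\lambda_\kappa(c)-\lambda_{i_m}(c),\qquad J(s)=\int_{m-1}^s\big(\lambda'_\kappa(c)-\lambda'_{i_m}(c)\big)c'.$$
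The function $\pi-\phi+J$ is constant, so $\phi-k=\pi-\langle\pi\rangle_m+J$ for some $k\in\CM$. By (a), we have $\|J\|\leq2C_0\varepsilon\|\phi\|$. As $\phi$ vanishes on a set of measure at least $2/d$, we have $2|k|\leq d\,\|\phi-k\|$. Therefore
$$\|\phi\|\leq(d+1)\|\phi-k\|\leq(d+1)\|\pi-\langle\pi\rangle_m\|+\tfrac12\|\phi\|.$$
It remains to multiply by $\rho_m$ and to sum over $m$.
\end{proof}

\subsection{Paths with a small defect}
Choose a point $x_\tau$ in each $U_\tau$, and let $X_0$ be the finite set formed by $x_\pm$ and the $x_\tau$. Take the direct sum of copies of $H_1(X,X_0;\ZM)$ indexed by the colours. Whenever $i\sim_\tau j$, identify the loop around $\tau$ in the $i$-th copy with the same loop in the $j$-th copy. Call $H$ the resulting finitely generated group.

Integration of an admissible tuple defines a real linear form on $H$, and every such linear form is obtained in this way. Indeed, by de Rham's theorem it is represented by closed real forms $\eta_i$. On $U'_\tau$ we may write $\eta_i=r_{\tau,i}\,d\arg\zeta+d\psi$ with $\psi(x_\tau)=0$. Subtracting the differential of a cut-off of $\psi$ changes no integral over a relative cycle, and makes the tuple admissible.

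Fix admissible tuples $\eta^1,\dots,\eta^M$ giving a basis of these linear forms. We define the \emph{height} of a class $\Gamma\in H$ and that of a coloured path by
$$h(\Gamma)=\max_a\Big|\int_\Gamma\eta^a\Big|,\qquad h(\kappa,c)=\max_a|S^{\eta^a}(\kappa,c)|.$$
Only finitely many classes have a height below a given bound.

For each colour $i$, choose a smooth function $\Phi_i$ supported in $\bigcup U'_\tau$ and equal on $U_\tau$ to $\int_\tau^x\lambda_{ii^*}dx$, where $i^*$ is the least colour with $i^*\sim_\tau i$. The closed forms $\tilde\lambda_i=\lambda_idx-d\Phi_i$ satisfy $\tilde\lambda_i=\tilde\lambda_j$ on $U_\tau$ when $i\sim_\tau j$. Hence they define a homomorphism $Z:H\to\CM$. We get finite sets
$$\Xi_R=\{Z(\Gamma):\ h(\Gamma)\leq R+1\}.$$

\begin{proposition}\label{P::Loja}
There are $C_1,\delta_1>0$, independent of $N$ and $R$, such that every $N$-slow coloured path with $D\leq\delta_1$ and $h(\kappa,c)\leq R$ satisfies
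$$\dist(S(\kappa,c),\Xi_R)\leq C_1D.$$
\end{proposition}
\begin{proof}
Let $\bar\kappa$ be equal to $i_m$ on $[m-1,m]$ for $m\leq N-1$, and to $i_{N-1}$ on $[N-1,N]$. For a tame tuple $\eta$, Lemma \ref{L::majority} gives
\begin{equation}\label{E::coarse}
|S^\eta(\kappa,c)-S^\eta(\bar\kappa,c)|\leq C_\eta D.
\end{equation}
The interval $[m,m+1]$ lies in $I_m\cap I_{m+1}$. So the same lemma, the triangle inequality and (a) give
\begin{equation}\label{E::jumps}
\sum_{m=1}^{N-2}\rho_m|\lambda_{i_mi_{m+1}}(c(m))|\leq CD.
\end{equation}
If $\delta_1$ is small, (b) shows that whenever $i_m\neq i_{m+1}$, the point $c(m)$ lies in a disc $U_\tau$ with $i_m\sim_\tau i_{m+1}$.

At each such point, insert a detour inside $U_\tau$ which goes to $x_\tau$ with colour $i_m$ and comes back the same way with colour $i_{m+1}$. Sorting the pieces of the new path by colour, we get a class $\Gamma\in H$. The detours contribute nothing to the integrals of the $\eta^a$ and of $\tilde\lambda$, since the two forms involved agree on $U_\tau$. It follows from \eqref{E::coarse} that
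$$h(\Gamma)=h(\bar\kappa,c)\leq R+CD\leq R+1$$
for small $\delta_1$. Moreover
$$S(\bar\kappa,c)-Z(\Gamma)=\sum_{m=1}^{N-2}(\Phi_{i_m}-\Phi_{i_{m+1}})(c(m)).$$
By (c) and \eqref{E::jumps}, this sum is $O(D)$. We conclude by applying \eqref{E::coarse} to $(\lambda_idx)$.
\end{proof}

\subsection{Displacement of the action}
\begin{definition}
An \emph{$N$-slow family} assigns to each colouring $\kappa$ with $|\kappa|=1/2$ an $N$-slow path $c_\kappa$ from $x_-$ to $x_+$, in a fixed homotopy class, so that $\kappa\mapsto c'_\kappa\in L^1$ is Lipschitz.

A \emph{holomorphic family} over a disc is a collection of families $c_{\kappa,\xi}$, holomorphic in the point $\xi$ of the disc, such that $S(\kappa,c_{\kappa,\xi})=\xi$. The number $N$ and the Lipschitz constant are required to be independent of $\xi$.
\end{definition}
We lift the paths of a family to the universal covering $\widetilde X$. As the metric is complete, they stay in a compact set depending only on $N$.

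\begin{proposition}\label{P::step}
There are $r_1,C_2>0$, independent of $N$ and $\delta$, with the following property. Let $(c_\kappa)$ be an $N$-slow family in which all paths have action $\xi_*$ and defect at least $\delta>0$. Then it is the member at $\xi_*$ of a $2N$-slow holomorphic family over the disc $|\xi-\xi_*|<r_1\delta$, and
$$h(\kappa,c_{\kappa,\xi})\leq h(\kappa,c_\kappa)+C_2|\xi-\xi_*|.$$
\end{proposition}
\begin{proof}
Fix $\kappa$ and write $c=c_\kappa$. On $I_m$, put
$$\theta_m=\frac{\overline{\pi_m}}{|\pi_m|+\delta/(4N)},\qquad Y_m(s)=\rho_m\int_{m-1}^s\big(\theta_m-\langle\theta_m\rangle_m\big).$$
Extend $Y_m$ by zero and put $Y=\sum Y_m$. We have $|Y_m|,|Y'_m|\leq2\rho_m$, hence $|Y|,|Y'|\leq5\rho(c)$. For $|z|\leq\varepsilon/20$, the path $c+zY$ is therefore well defined, homotopic to $c$ and $2N$-slow.

\smallskip
\emph{Upper bound.} For a tame tuple $\eta$ and $|z|\leq\varepsilon/20$, we have
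\begin{equation}\label{E::upper}
|S^\eta(\kappa,c+zY)-S^\eta(\kappa,c)|\leq C_\eta|z|D.
\end{equation}
To see this, write the derivative of $S^\eta(\kappa,c+tzY)$ with respect to $t\in[0,1]$ as the sum of the variations in the directions $zY_m$. The form $\eta_{i_m}$ is closed and $Y_m$ vanishes at the ends of $I_m$. So, in the $m$-th variation, we may replace $\eta_\kappa$ by $\eta_\kappa-\eta_{i_m}$. By tameness and (a), this variation is at most
$$C|z|\int_{I_m}|\lambda_\kappa(c)-\lambda_{i_m}(c)|\,\big(|Y'_m|+|Y_m|\big)\,ds.$$
Now \eqref{E::upper} follows from Lemma \ref{L::majority}.

\smallskip
\emph{Lower bound.} The function $\Theta(z)=(S(\kappa,c+zY)-\xi_*)/D$ is holomorphic. By \eqref{E::variation},
$$D\,\Theta'(0)=\sum_m\int_{I_m}\frac{|\pi_m|^2}{|\pi_m|+\delta/(4N)}\,ds\geq D-\frac\delta2\geq\frac D2.$$
By \eqref{E::upper}, we have $|\Theta(z)|\leq C|z|$. Cauchy's inequalities give a constant $z_1\in(0,\varepsilon/20)$ such that $|\Theta'(z)-\Theta'(0)|\leq1/4$ for $|z|\leq z_1$. On this disc
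\begin{equation}\label{E::lower}
|\Theta(z)-\Theta(z')|\geq|z-z'|/4,
\end{equation}
and by Rouch\'e's theorem $\Theta$ takes every value of modulus less than $r_1=z_1/4$. For $|\xi-\xi_*|<r_1\delta$, we put
$$z_\kappa(\xi)=\Theta^{-1}\big((\xi-\xi_*)/D\big),\qquad c_{\kappa,\xi}=c+z_\kappa(\xi)Y.$$
This path has action $\xi$. As $|z_\kappa(\xi)|D\leq4|\xi-\xi_*|$, the bound on the height follows from \eqref{E::upper}.

\smallskip
\emph{Dependence on $\kappa$.} Here the constants may depend on $N$, $\delta$ and the given family. The paths have bounded speed and lie in a compact set, on which $\rho$, $\lambda_i$ and $\lambda'_i$ are bounded and Lipschitz. Hence $\pi$, $\pi_m$, $\theta_m$ and $Y'$ are successively seen to be Lipschitz functions of $\kappa$ with values in $L^1$. The colours $i_m$ do not enter their definition. It follows that $S(\kappa,c+zY)$ is Lipschitz in $\kappa$, uniformly in $z$. By \eqref{E::lower} and $D\geq\delta$, so is $z_\kappa(\xi)$, uniformly in $\xi$. Thus $\kappa\mapsto c'_{\kappa,\xi}$ is uniformly Lipschitz.
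\end{proof}

\section{Analytic continuation of iterated integrals}
From now on the colours are all the indices $0,\dots,d-1$. The constructions of Section \ref{S::paths} are applied after identifying repeated roots.

\subsection{The integral attached to a word}
Let $(i_1,\dots,i_n)$ be a word in the colours, and put $i_0=0$. Denote by $n'$ the number of non-zero letters. Let $\beta_1,\dots,\beta_n$ be holomorphic functions on $X$. On $\widetilde X^n$, with the convention $x_0=x_-$ and $x_{n+1}=x_+$, consider
$$\omega=\beta_1(x_1)\cdots\beta_n(x_n)\,dx_1\wedge\dots\wedge dx_n,\qquad\St=\sum_{k=1}^n\int_{x_k}^{x_{k+1}}\lambda_{i_k}dx.$$
The form $\omega$ is closed and vanishes on every complex hypersurface. In particular it vanishes on the \emph{walls} $\{x_k=x_{k+1}\}$, $0\leq k\leq n$.

Let $\Delta$ be the simplex $0=s_0\leq s_1\leq\dots\leq s_n\leq s_{n+1}=1$. A point $s\in\Delta$ defines the colouring $\kappa$ equal to $i_k$ on $[s_k,s_{k+1}]$. Let $\Pi\subset\Delta$ be the polytope $\{|\kappa|\leq1/2\}$. Let $\Pi'$ be its face $\{|\kappa|=1/2\}$, with the boundary orientation. This face is empty if $n'=0$.

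Given paths $c_\kappa$ in $\widetilde X$ from $x_-$ to $x_+$, we put
$$\chi(s)=(c_\kappa(s_1),\dots,c_\kappa(s_n)).$$
Then $\St\circ\chi=S(\kappa,c_\kappa)$, and $\chi$ sends each face of $\Delta$ into a wall. All maps $\chi$ below are Lipschitz, so Stokes' formula applies to them.

We shall use the following bound on Jacobians. Suppose that $\Lambda$ bounds both $|c'_\kappa|$ and the Lipschitz constant of $\kappa\mapsto c'_\kappa\in L^1$. Moving one $s_j$ by $t$ changes $\kappa$ on a set of measure at most $|t|$. So it changes the vector of increments $(x_k-x_{k-1})_{1\leq k\leq n}$ by at most $3\Lambda|t|$ in the $\ell^1$ norm. Passing to increments does not alter the Jacobian, and a determinant is at most the product of the $\ell^1$ norms of its columns. Hence
\begin{equation}\label{E::Jacobian}
|\det(\dd x_k/\dd s_j)|\leq(3\Lambda)^n.
\end{equation}

We now choose the \emph{initial paths}. Fix $x_-$, and let $|x_+-x_-|$ and $|\xi|$ be less than $2r_0$. For $|\kappa|\leq1/2$, we require $c(0)=x_-$ and
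$$c'=\frac{2\xi}{\lambda_\kappa(c)}\ \text{ on }\{\kappa\neq0\},\qquad c'=\frac1{1-|\kappa|}\Big(x_+-x_--\int_{\kappa\neq0}\frac{2\xi\,ds}{\lambda_\kappa(c)}\Big)\ \text{ on }\{\kappa=0\}.$$
For small $r_0$, the integrated form of this equation is a contraction, in the uniform norm, on the paths contained in a small disc around $x_-$. The solution ends at $x_+$, is holomorphic in $(x_+,\xi)$, and has action $2|\kappa|\xi$. Its speed is bounded, and the equation shows that $\kappa\mapsto c'\in L^1$ is Lipschitz, with constants independent of $(x_+,\xi)$. For $|\kappa|=1/2$, these paths form a holomorphic family over $|\xi|<2r_0$.

With these paths we define the holomorphic function
$$F(x_+,\xi)=\int_\Pi\chi^*\omega,$$
and we put $F=1$ for the empty word. By \eqref{E::Jacobian}, there are a constant $C$ and a compact $K\subset X$, independent of the word, such that
\begin{equation}\label{E::bound}
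|F|\leq\frac{C^n}{n!}\prod_{k=1}^n\sup_K|\beta_k|.
\end{equation}

\begin{lemma}\label{L::recursion}
Let $F^-$ be the function obtained by deleting $i_n$ and $\beta_n$. Then
$$\big(\dd_{x_+}+\lambda_{i_n}(x_+)\dd_\xi\big)F=\beta_n(x_+)F^-.$$
Moreover $F$ is divisible by $\xi^{n'}$, and $F(x_-,\xi)$ is divisible by $\xi^n$.
\end{lemma}
\begin{proof}
Move $(x_+,\xi)$ along an arc on which $d\xi=\lambda_{i_n}(x_+)dx_+$, and apply Stokes' formula to the product of this arc with $\Pi$. Along the arc, the hypersurface $\{\St=\xi\}$ of $\widetilde X^n$, which contains the image of $\Pi'$, does not move. Neither do the walls with $k<n$. Thus only the face $\{s_n=1\}$ contributes. This face is the polytope of the shorter word, with the same colourings and hence the same paths, and $x_n=x_+$ on it. So the increment of $F$ equals $\int\beta_nF^-dx_+$, which is the first assertion.

Up to sign, $dx_1\wedge\dots\wedge dx_n$ is the product of the forms $d(x_{k+1}-x_k)$, $1\leq k\leq n$. On the image of $\chi$, the increment $x_{k+1}-x_k$ vanishes at $\xi=0$ if $i_k\neq0$. It does so for all $k$ if $x_+=x_-$. This gives the second assertion.
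\end{proof}

\subsection{Continuation along allowed paths}
\begin{proposition}\label{P::continuation}
Fix $x_+$. There is a filtered set $\Omega$, contained in $Z(H)$, with the following property. For each allowed path $\gamma$ there are $r,C>0$ and a compact $K\subset X$ such that, for all words and all $\beta_k$:
\begin{enumerate}
\item the function $F(x_+,\cdot)$ can be continued along $\gamma$;
\item its continuation at any point of $\gamma$ is holomorphic in the disc of radius $r$ centred there, and satisfies \eqref{E::bound} in that disc.
\end{enumerate}
If the $\beta_k$ depend holomorphically on a parameter, so does the continuation.
\end{proposition}
\begin{proof}
If $n'=0$, then $F$ does not depend on $\xi$. We assume $n'\geq1$.

\smallskip
\emph{The function defined by a holomorphic family.} A holomorphic family gives a map $\chi(\xi,s)$, $s\in\Pi'$, which is holomorphic in $\xi$ and Lipschitz in $s$. We define a holomorphic function $G$ by integration over the fibre:
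$$G(\xi)\,d\xi=\int_{\Pi'}\chi^*\omega.$$
For the initial paths, Stokes' formula on the product of a segment of the $\xi$-plane with $\Pi$ gives $G=\dd_\xi F$.

The equation of $\Pi'$ has coefficients $0,\pm1$. Solving it for one of the $s_j$, we parametrise $\Pi'$ by a subset of a simplex of volume $1/(n-1)!$. In the argument for \eqref{E::Jacobian}, the columns corresponding to $s$ now have norm at most $6\Lambda$. The column corresponding to $\xi$ has norm at most $\|\dd_\xi c'\|_{L^1}$, which Cauchy's inequalities bound on any smaller disc. So $G$ satisfies an estimate of the form \eqref{E::bound} on any smaller disc, with $C$ and $K$ independent of the word.

\smallskip
\emph{Gluing.} If two holomorphic families have the same member at $\xi_*$, their functions $G$ agree near $\xi_*$. Indeed, for small $t>0$ and $|\xi-\xi_*|<t/2$, Cauchy's formula reads
$$2\pi i\,G(\xi)=\int_{\{|\xi'-\xi_*|=t\}\times\Pi'}\chi^*\Big(\frac{\omega}{\St-\xi}\Big).$$
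On the domain of integration, the two maps $\chi$ are at distance $O(t)$. Interpolate linearly between them in the coordinates $x_k$. This homotopy keeps the boundary of $\Pi'$ in the walls. Along it $\St=\xi'+O(t^2)$, so it avoids the pole. By Stokes' formula the two integrals are equal.

\smallskip
\emph{A chain of holomorphic families.} Let $R_0$ bound the heights of the initial paths. Put $\Omega_\ell=\emptyset$ for $\ell<r_0$, and $\Omega_\ell=\Xi_{R_0+C_2\ell}$ for $\ell\geq r_0$. Let $\gamma$ be an allowed path of length $L$. Up to length $r_0$ it stays in the disc $|\xi|\leq r_0$, where there is nothing to prove.

The set $\{(\ell,\xi):\xi\in\Omega_\ell\}$ is closed. So there is $\delta_2>0$ such that $\dist(\gamma(\ell),\Omega_\ell)\geq\delta_2$ for $r_0\leq\ell\leq L$. Put
$$\delta=\min(\delta_1,\delta_2/C_1),\qquad r=\tfrac13\min(r_0,r_1\delta),\qquad\ell_k=r_0+kr.$$
Suppose that $\ell_k\leq L$, and that we have a family with action $\gamma(\ell_k)$ and heights at most $R_0+C_2\ell_k$. For $k=0$ we take the initial paths. By Proposition \ref{P::Loja}, all the defects are at least $\delta$. By Proposition \ref{P::step}, the family extends to a holomorphic family over the disc of radius $3r$ centred at $\gamma(\ell_k)$. If $\ell_{k+1}\leq L$, its member at $\gamma(\ell_{k+1})$ satisfies the hypothesis for $k+1$.

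The number $N$ doubles at each step, but $r$ does not depend on $N$. Hence finitely many steps cover $\gamma$. The families do not depend on the word or on the $\beta_k$. By the gluing property, their functions $G$ continue $\dd_\xi F$ along $\gamma$. They satisfy the required estimate on the discs of radius $2r$ centred at the points $\gamma(\ell_k)$. Integrating along $\gamma$ completes the proof.
\end{proof}

\section{Proof of the resurgence of WKB expansions (Theorem \ref{T::WKB})}\label{S::WKB}

\subsection{Reduction to a triangular system}
For $0\leq j\leq d-1$, put $Q_j=(\hbar\dd-y_{j+1})\cdots(\hbar\dd-y_{d-1})$, with $Q_{d-1}=1$. The following division lemma is proved in the appendix.

\begin{lemma}\label{L::division}
There are series $b_j=\sum_lb_{jl}\hbar^l$, with $b_{jl}\in\OM(X\times\CM)$, such that
$$W=(\hbar\dd-y_0)Q_0-\hbar\sum_{j=0}^{d-1}b_jQ_j$$
is a right factor of $g$. For every compact $K\subset X\times\CM$ and every $L>0$, the sum $\sum_l\sup_K|b_{jl}|\,L^l/l!$ is finite.
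\end{lemma}
Write $Q_j\psi=w_j\exp(\hbar^{-1}\int y_0\,dx)$. The equation $W\psi=0$ becomes
\begin{equation}\label{E::system}
\dd w_0=\sum_{j=0}^{d-1}b_jw_j,\qquad(\hbar\dd+\lambda_j)w_j=w_{j-1}\quad(1\leq j\leq d-1).
\end{equation}

\subsection{Summation over words}
Call a word \emph{regular} if $i_{k-1}=i_k-1$ whenever $i_k\neq0$. There are at most $2^n$ regular words of length $n$. In such a word, a run of non-zero letters has length at most $d-1$. Hence
\begin{equation}\label{E::count}
n-n'\geq\frac{n+1}d-1.
\end{equation}
A \emph{decoration} is the choice of an integer $l_k\geq0$ for each $k\geq 1$ with $i_k=0$. We put $|l|=\sum l_k$. We take $\beta_k=b_{i_{k-1}l_k}$ if $i_k=0$, and $\beta_k=1$ otherwise. For $x=x_+$ near $x_-$, define
\begin{equation}\label{E::sum}
w_j=\sum\hbar^{|l|-n'}B^{-1}F.
\end{equation}
The sum is over the decorated regular words with $i_n=j$, the empty word being counted for $j=0$.

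By Lemma \ref{L::recursion}, no negative power of $\hbar$ occurs. The Borel transform of the general term is the $|l|$-fold primitive, from the origin, of $\dd_\xi^{n'}F$. Let $\gamma$ be an allowed path of length $L$. By Proposition \ref{P::continuation} and Cauchy's inequalities, this Borel transform is bounded, within distance $r/2$ of $\gamma$, by
$$\frac{(L+r)^{|l|}}{|l|!}\cdot n'!\Big(\frac2r\Big)^{n'}\cdot\frac{C^n}{n!}\prod_k\sup_K|\beta_k|.$$
We have $|l|!\geq\prod l_k!$ and $n'!/n!\leq1/(n-n')!$. By Lemma \ref{L::division}, the sum over all decorated regular words of length $n$ is therefore at most $C_3^n\max1/(n-n')!$, locally uniformly in $\mu$. This is summable by \eqref{E::count}. Hence, for each $x_+$, the $w_j$ are $\Omega$-resurgent families.

Near $\xi=0$, the bound \eqref{E::bound} gives the same estimates uniformly in $x_+$. We may therefore differentiate \eqref{E::sum} term by term. Lemma \ref{L::recursion} gives
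$$\dd B^{-1}F=\beta_nB^{-1}F^-\quad(i_n=0),\qquad(\hbar\dd+\lambda_{i_n})B^{-1}F=\hbar B^{-1}F^-\quad(i_n\neq0).$$
In the second case we have used that $F$ vanishes at $\xi=0$. After summation, these identities show that the $w_j$ solve \eqref{E::system}.

A non-empty word ending in $0$ has $n>n'$. By Lemma \ref{L::recursion}, its term vanishes at $x=x_-$, $\hbar=0$. So $w_0=1$ there. At $\hbar=0$, the system \eqref{E::system} gives $w_j=w_{j-1}/\lambda_j$ and a linear first order equation for $w_0$. Thus the leading term of $w=w_{d-1}$ vanishes nowhere on $\{|x-x_-|<2r_0\}\times\CM$.

By uniqueness of $P$, we get $P=y_0+\hbar\,\dd w/w$. Along an arc of this disc from $x_-$ to $x_+$,
$$\int P\,dx=\int y_0\,dx+\hbar\log w(x_+,\mu,\hbar)-\hbar\log w(x_-,\mu,\hbar).$$
By Corollary \ref{C::nonlinear}, this is a resurgent family. The radius $r_0$ can be chosen uniformly for $x_-$ on the path $\alpha$, so $\alpha$ is a finite union of such arcs. The resulting filtered set lies in the sum of finitely many groups $Z(H)$. This proves Theorem \ref{T::WKB}.\qed

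\section{Resurgence of the perturbative expansions}\label{S::proof}

\subsection{The spectrum}\label{SS::spectrum}
Give $x,y$ the weight $1$ and $\hbar$ the weight $2$. The weight filtration of $\widehat\Qt$ is given by the powers of the maximal ideal, so $\varphi$ extends to $\widehat\Qt$ and preserves it.

A linear symplectic change of generators keeps $f$ polynomial. After such a change, we may assume that the linear part of $\varphi$ is $(x,y)\mapsto(x+\alpha_0y,y)$ with $\alpha_0\in\CM$. Here $x$ can be taken proportional to any linear form which does not divide the quadratic part of $\sigma(f)$.

An automorphism tangent to the identity is the exponential of a derivation which raises the weight. Such a derivation has the form $\hbar^{-1}[A,\cdot]$, where $A$ has only terms of weight at least $3$ (\cite{Garay}, Subsection 2.2, applied weight by weight). So $\varphi$ is the conjugation by $e^{A/\hbar}e^{\alpha_0y^2/2\hbar}$.

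This operator is invertible on the completion $\Ft$ of $\CM[x,\hbar,\hbar^{-1}]$ for the weight. The operator $\varphi(f)=v(\hbar x\dd,\hbar)$ is diagonal in the basis $(x^n)$. Hence the eigenvalues of $f$ on $\Ft$, which are its Rayleigh--Schr\"odinger series, are exactly the $E_n=v(n\hbar,\hbar)$.

Write $\omega_0z+\omega_1\hbar$ for the linear part of $v$, with $\omega_0\neq0$. Then $E_n=(n\omega_0+\omega_1)\hbar+O(\hbar^2)$, and the part of weight $2$ of $f$ is $\omega_0(x-\alpha_0y)y+\omega_1\hbar$.

\subsection{The normal form as a period}
Substitute $y=x\tilde y$ in $\sigma(f)$ and divide by $x^2$. The implicit function theorem gives a holomorphic root $y_0(x)=O(x^2)$ of $\sigma(f)$, with $\dd_y\sigma(f)(x,y_0)=\omega_0x+O(x^2)$. Choose $r>0$ such that $y_0$ is defined for $|x|\leq2r$ and is a simple root for $0<|x|\leq2r$.

On a thin annulus around the circle $|x|=r$, this root deforms to a simple root $y_0(x,E)$ of $\sigma(f)-E$, for small $E$. Let $P(x,E,\hbar)$ be the corresponding WKB series for $f-E$. Put
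$$\nu(E,\hbar)=\frac1{2\pi i}\oint_{|x|=r}P(x,E,\hbar)\,dx.$$
The coefficients of this series are holomorphic in a common disc around $E=0$.

\begin{lemma}\label{L::period}
We have $\nu=u$.
\end{lemma}
\begin{proof}
Put $\phi=\int_0^xy_0\,dx=O(x^3)$. Then
$$e^{-\phi/\hbar}fe^{\phi/\hbar}=\hbar L_1+\hbar^2L_2+\cdots,$$
where the $L_k$ are holomorphic differential operators on $|x|<2r$ and
$$L_1=(\omega_0x+O(x^2))\dd+\omega_1+O(x).$$
The only singular point of $L_1$ in the disc is the origin, and it is regular singular.

Fix $n\geq0$. On power series, $L_1-n\omega_0-\omega_1$ is triangular with diagonal entries $(j-n)\omega_0$. On $\OM(|x|<2r)$, its kernel is therefore spanned by a function $\psi_0=x^n+\cdots$ which has no other zero, and its image is a complement to $\CM\psi_0$. We can thus solve, order by order, the equation $f\psi=E\psi$ with
$$\psi=e^{\phi/\hbar}\sum_{k\geq0}\psi_k\hbar^k,\qquad E=(n\omega_0+\omega_1)\hbar+O(\hbar^2),$$
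the $\psi_k$ being holomorphic in the disc. As $\psi\in\Ft$, we have $E=E_n$.

On the annulus, uniqueness gives $P(x,E_n,\hbar)=\hbar\,\dd\psi/\psi$. The argument principle then yields $\nu(E_n,\hbar)=n\hbar$. So the formal series $\nu(v(z,\hbar),\hbar)-z$ vanishes at $z=n\hbar$ for every $n$. Each of its homogeneous components vanishes on infinitely many lines, hence is zero.
\end{proof}

\subsection{Proof of Theorem \ref{T::Morse}}
Fix a small $E$ and apply Theorem \ref{T::WKB} to $g=f-E-\hbar\mu$. For $\alpha$, take a lift of a loop in the annulus which is homotopic to the circle and avoids $T$. The WKB series of $g$ is $P(x,E+\hbar\mu,\hbar)$. By Lemma \ref{L::period}, the series $u(E+\hbar\mu,\hbar)$ is a resurgent family. This proves the statement on $u$.

Write $u=\sum u_k(E)\hbar^k$. Given a small $z$, let $E$ be the solution of $u_0(E)=z$ near $0$, so that $u'_0(E)\neq0$. For $\mu_1\in\CM$, we have $v(z+\hbar\mu_1,\hbar)=E+\hbar\mu(\hbar)$, where $\mu(\hbar)$ solves
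$$\hbar^{-1}\big(u(E+\hbar\mu,\hbar)-z\big)=\mu_1.$$
The left-hand side is a resurgent family with constant term $u'_0(E)\mu+u_1(E)$. After division by $u_0'(E)$, the equation takes the form $\mu=\mu_0+R(\mu,\hbar)$, where $R$ does not depend on $\mu_1$ and vanishes at $\hbar=0$. Corollary \ref{C::nonlinear} gives the statement on $v$. Finally we take the union of the two filtered sets.\qed

\subsection{Complementary result: singularities for Schr\"odinger operators}
Call $\xi_0$ a \emph{singular point} of a germ if it is the end of a rectifiable path from $0$ along which the germ can be continued up to, but not including, the endpoint.

\begin{proposition}
Let $f=p^2+V(q)$, where $V=q^2+O(q^3)$ is a polynomial. The singular points of the $BE_n$ lie in the group $\mathcal P$ generated by the integrals $2\int\sqrt V\,dq$ along paths whose two ends are zeros of $V$.
\end{proposition}
\begin{proof}
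The singular points of the Borel transform of an $\Omega$-resurgent series lie in $\bigcup\Omega_L$. Indeed, a path of length $L$ ending outside this set can be perturbed, away from its end, so as to avoid $\Omega_{L+1}$ after leaving $0$, without changing the continuation. It is then allowed.

Take $x$ proportional to $q$, and let $T$ be the set of zeros of $V$. There are two colours, with $\lambda_0=0$ and $\lambda_1dx=\pm2\sqrt V\,dq$. We have $0\sim_\tau1$ exactly at the punctures above $T$.

In the definition of $\Xi_R$ we may keep only the classes $\Gamma$ which occur in the proof of Proposition \ref{P::Loja}. For these, $Z(\Gamma)$ is the integral of $\lambda_1dx$ over a chain whose boundary consists of such punctures and of $x_\pm$. Let $q_1,\dots,q_m$ be the points used to cut the loop $\alpha$ into arcs. A singular point $\xi_0$ then satisfies
$$\xi_0\in\mathcal P+\sum_k2\ZM\int_0^{q_k}\sqrt V\,dq.$$
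The $q_k$ can be moved freely in small discs, and $E_n$ does not depend on them. If $\xi_0\notin\mathcal P$, this relation confines $(q_1,\dots,q_m)$ to a countable union of proper analytic subsets, which is absurd.
\end{proof}

\appendix
\section{Proof of the division lemma}
After dividing $g$ on the left by the leading coefficient of $g_0$, we may write
$$g=(\hbar\dd-y_0)Q_0+\hbar\tilde g,$$
where $\tilde g$ is a polynomial in $\hbar\dd$ with coefficients in $\OM(X)[\hbar,\mu]$. Let $m\geq1$ bound its order.

Regard $b=(b_j)$ as unknown. The operator $W$ is monic of order $d$ in $\hbar\dd$, and the $Q_j$ are monic of orders $d-1,\dots,0$. Euclidean division therefore gives
$$\tilde g=UW-\sum_j\Psi_j(b)Q_j.$$
The unknowns enter $W$ through the $\hbar b_i$. So $\Psi_j(b)$ is a polynomial, with coefficients in $\OM(X)[\hbar,\mu]$, in the quantities $\hbar^{k+1}\dd^kb_i$, $0\leq k\leq m$. If $b=\Psi(b)$, then $g=(1+\hbar U)W$. This fixed point equation has a unique formal solution, since each iteration of $\Psi$ determines one more power of $\hbar$.

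We estimate the solution with norms of Nagumo type. Let $\mu$ range over a compact set, and take a disc of radius $\varrho$ in $X$ whose closed double still lies in $X$. Fix $l\geq1$. For $0\leq i\leq l$, let $\Delta_i$ be the concentric disc of radius $(2-i/l)\varrho$. Put $\theta=m/(m+1)$ and $t=t_0\,l^{-\theta}$, with $0<t_0\leq1$. On series taken modulo $\hbar^{l+1}$, the norm
$$\Big\|\sum_i w_i\hbar^i\Big\|=\sum_{i\leq l}t^i\sup_{\Delta_i}|w_i|$$
is submultiplicative. For $k\leq m$ we have $k\leq\theta(k+1)$, so Cauchy's inequalities give
$$\|\hbar^{k+1}\dd^kw\|\leq k!\,(l/\varrho)^k\,t^{k+1}\|w\|\leq k!\,\varrho^{-k}\,t_0\|w\|.$$
The coefficients of $\Psi$ have norms bounded independently of $l$ and $t_0$. Hence there are $M$ and $t_0$, independent of $l$, such that $\Psi$ maps the ball of radius $M$ into itself. Iterating from $b=0$, we get $\|b_j\|\leq M$, and therefore
$$\sup_{\Delta_l}|b_{jl}|\leq M\,t_0^{-l}\,l^{\theta l}.$$
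The disc $\Delta_l$ is the original disc of radius $\varrho$, and $\theta<1$. Covering a compact subset of $X$ by finitely many such discs proves Lemma \ref{L::division}.\qed

\end{document}
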